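\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bg}{\mathbf g}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bN}{\mathbf N}
\newcommand{\bd}{\mathbf d}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
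\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Stability of viscous roll-waves: from St.~Venant to Navier--Stokes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the spectral stability theory of viscous St.~Venant roll-waves, at
any amplitude and Froude number, carries over to the two-dimensional
free-boundary Navier--Stokes equations for a thin layer sliding down an incline
with quadratic bottom friction. Every St.~Venant roll-wave is a limit of
Navier--Stokes roll-waves as the aspect ratio tends to zero. If it satisfies the
standard diffusive stability conditions, then the Navier--Stokes waves are
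spectrally stable to perturbations of all wavelengths. If it has unstable
spectrum, then so do they. The main difficulty comes from wavelengths comparable
to the depth or shorter, where the shallow-water approximation fails and, in the
absence of surface tension, the damping degenerates. We determine the eigenvalues
in this range to leading order. They are stable for every roll-wave, because the
effect of surface stretching cancels over a period. Combined with results of
Barker, Johnson, Noble, Rodrigues and Zumbrun, this yields spectrally stable
Navier--Stokes roll-waves, and shows that their band of stable periods near onset
is the one predicted by the Korteweg--de Vries/Kuramoto--Sivashinsky equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns periodic traveling waves, or \emph{roll-waves}, on a thin
layer of viscous fluid flowing down an incline. The flow obeys the free-boundary
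Navier--Stokes equations, in nondimensional form
\begin{equation}\label{NS}
\begin{aligned}
&\pa_t\bu+\bu\cdot\nabla\bu=\dv\sT+\bg,\qquad \dv\bu=0
 &&\text{for }0<y<\eps h(x,t),\\
&\sT\bn=0,\qquad \eps(\pa_th+u_1\pa_xh)=u_2&&\text{at }y=\eps h(x,t),\\
&u_2=0,\qquad \mu\,\pa_yu_1=\eps|u_1|u_1&&\text{at }y=0 .
\end{aligned}
\end{equation}
Here $x$ and $y$ are distances along and above the plane, $\bn$ is the outer unit
normal, $D\bu$ is the symmetric part of $\nabla\bu$, and
\[
\sT=\sT[\bu,P]=-P\,\mathrm I+2\mu D\bu,\qquad \bg=\big(1,-1/(\eps F^2)\big).
\]
The small parameter $\eps$ is the ratio of depth to length, $F$ is the Froude
number, and $\mu$ is the viscosity. The last boundary condition is a quadratic
friction law. There is no surface tension. As $\eps\to0$, one formally obtains
\cite{GP,Ma} the viscous St.~Venant equations
\begin{equation}\label{SV}
\pa_th+\pa_x(hu)=0,\qquad
\pa_t(hu)+\pa_x\Big(hu^2+\frac{h^2}{2F^2}\Big)=h-|u|u+\nu\,\pa_x(h\,\pa_xu),
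\end{equation}
with $\nu=4\mu$. We fix $F>0$ and $\nu>0$.

The roll-waves of \eqref{SV} have a well-developed stability theory. Barker,
Johnson, Noble, Rodrigues and Zumbrun \cite{BJNRZ} proved that near the onset of
instability, $F\to2^+$, their stability is decided by the Korteweg--de
Vries/Kuramoto--Sivashinsky (KdV-KS) equation, and they computed the stability
diagram numerically for larger $F$. They single out as the central open problem
the derivation of the small-amplitude picture from the Navier--Stokes equations.

Our goal is to show that the whole stability diagram of \eqref{SV}, with no
restriction on amplitude or Froude number, is the limit of that of \eqref{NS}.
Convergence of solutions on bounded time intervals does not give this. Stability
involves arbitrarily long waves, whose decay rates tend to zero. It also involves
waves shorter than the depth, which \eqref{SV} does not describe at all, and which
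could in principle destabilize every large roll-wave.

\subsection{Summary of previous work}

\subsubsection{Diffusive spectral stability conditions}
A \emph{St.~Venant roll-wave} is a nonconstant smooth solution
$(h_0,u_0)(x-c_0t)$ of \eqref{SV} with $h_0>0$ and some period $L_0$. By
conservation of mass,
\[
U_0:=u_0-c_0=-m_0/h_0
\]
for a constant $m_0$. We check in Lemma~\ref{l:trans} that $m_0>0$ and $u_0>0$.
In the co-moving frame, perturbations $e^{\lambda t}(\eta,v)$ of $(h_0,u_0)$ solve
\begin{equation}\label{SVlin}
\begin{aligned}
h_0\big(\lambda v+(U_0v)'\big)+(U_0U_0'-1)\eta+F^{-2}(h_0\eta)'+2u_0v
 -\nu(h_0v'+U_0'\eta)'&=0,\\
\lambda\eta+(U_0\eta+h_0v)'&=0 .
\end{aligned}
\end{equation}
We call $\lambda$ an \emph{eigenvalue} with Floquet exponent $\xi\in[-\pi,\pi]$ if
there is a nonzero solution that is multiplied by $e^{i\xi}$ over one period. The
\emph{spectrum} is the set of all eigenvalues \cite{G}, and the wave is
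\emph{spectrally unstable} if it meets $\{\re\lambda>0\}$. The standard stability
conditions are the following.
\begin{itemize}
\item[(D1)] Every nonzero eigenvalue has negative real part.
\item[(D2)] For some $\theta>0$, all eigenvalues satisfy
$\re\lambda\le-\theta\xi^2$.
\item[(D3)] At $\xi=0$, the eigenvalue $\lambda=0$ has algebraic multiplicity two.
\item[(H1)] The two eigenvalues issuing from it expand as
$\lambda_j(\xi)=\alpha_j\xi+o(\xi)$, with $\alpha_1\neq\alpha_2$.
\end{itemize}
For \eqref{SV} they imply nonlinear modulational stability \cite{JZN,RZ}, with
long-time behavior described by Whitham's equations \cite{JNRZ2}.

\subsubsection{The stability diagram for St.~Venant}
Near onset the conditions have been verified rigorously. The next statement is
\cite[Theorems 1.6 and 1.8, Proposition 1.4]{BJNRZ}, in the numbering of the arXiv
version. It rests on the analysis of KdV-KS in \cite{JNRZ1} and on Barker's
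computer-assisted proof \cite{B}. It is stated there in Lagrangian coordinates;
Appendix~\ref{app} recalls why this makes no difference.

\begin{proposition}[Onset \cite{BJNRZ}]\label{p:onset}
There are constants $X_{\min}\approx6.284$, $X_l\approx8.44$, $X_r\approx26.06$ and
$X_{\max}\approx48.3$ with the following property. Let
$X\in[X_{\min},X_{\max}]\setminus\{X_l,X_r\}$ and $F=2+\delta^2$, with
$0<\delta<\delta_0(X,\nu)$. Then \eqref{SV} has a roll-wave with
$h_0=1+O(\delta^2)$ and $\int_0^{L_0}h_0\,dx=\nu^{1/2}X/\delta$, which after
rescaling is close to a cnoidal wave of period $X$. It satisfies
{\rm(D1)--(D3)} and {\rm(H1)} if $X_l<X<X_r$, and is spectrally unstable otherwise.
\end{proposition}

The computations of \cite{BJNRZ} indicate that the stable band continues to waves
of large amplitude and closes at a finite Froude number. For the inviscid system,
see \cite{JNRYZ}.

\subsubsection{The Navier--Stokes equations}
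Bresch and Noble \cite{BN} justified the viscous shallow-water limit for the
initial value problem. Stevenson and Tice \cite{ST} constructed Navier--Stokes
bores from heteroclinic St.~Venant profiles. They use the scaling of \eqref{NS}
with a linear friction law, and their theorem is the closest precedent for our
existence result. Over a no-slip bottom, Hopf bifurcation from the flat film was
studied by Nishida, Teramoto and Yoshihara \cite{NTY}, and Abraham and Wheeler
\cite{AW} constructed global branches of roll-waves. Banihashemi and Nguyen
\cite{BaN} obtained large waves sustained by an applied surface stress, and proved
their stability for the Stokes equations. We are not aware of a result in this
literature that determines the Floquet spectrum of a large gravity-driven wave.

\subsection{Description of main results}

\subsubsection{Existence}
Fix a St.~Venant roll-wave and let $\T=\R/L_0\mathbb Z$. Consider a smooth
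traveling wave of \eqref{NS} with speed $c$ and period $L=L_0/k$, whose velocity
$\bU=\bu-(c,0)$ in the co-moving frame satisfies $U_1<0$. Its streamlines are
graphs. If $-\eps m$ is the total flux of $\bU$, we write
\[
y=\eps H(kx,\zeta),\qquad 0\le\zeta\le1,
\]
for the streamline below which the flux is $-\eps m\zeta$. For functions $G$ on
$\T\times(0,1)$ that vanish at $\zeta=0$, set
\begin{equation}\label{norms}
\bd G=(G_{x\zeta},\ \eps^{-1}G_{\zeta\zeta},\ \eps G_{xx}),\qquad
\|G\|_V^2=\|G_\zeta\|_{L^2}^2+\|\bd G\|_{L^2}^2,\qquad
\|G\|_\sX^2=\sum_{j\le10}\|\pa_x^jG\|_V^2 .
\end{equation}
We measure the distance between the two waves by
\begin{equation}\label{rho}
\rho=\eps+\|H-\zeta h_0\|_\sX+|c-c_0|+|m-m_0|+|k-1| .
\end{equation}
Up to the dilation $x\mapsto kx$, it controls $h-h_0$ in $C^{10}$ and $u_1-u_0$ in
$L^\infty$. All constants below, including those implicit in $\lesssim$, may depend
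on $F$, $\nu$ and the St.~Venant wave, but not on $\eps$.

\begin{theorem}[Existence]\label{t:exist}
For every St.~Venant roll-wave there are $\eps_0,C>0$ such that, for
$0<\eps<\eps_0$, system \eqref{NS} has a smooth periodic traveling wave with
$\rho\le C\eps$.
\end{theorem}

No nondegeneracy hypothesis is needed.

\subsubsection{Stability}
The linearization of \eqref{NS} is written out in \eqref{NSlin}. Its eigenvalues and
spectrum are defined as for \eqref{SVlin}. Our main result applies to every
Navier--Stokes wave near the St.~Venant wave, and in particular to those of
Theorem~\ref{t:exist}.

\begin{theorem}[Limiting stability conditions]\label{t:main}
For every St.~Venant roll-wave there are $\rho_0,\theta>0$ such that the following
holds for all periodic traveling waves of \eqref{NS} with $\rho\le\rho_0$.
\begin{enumerate}
\item[(i)] If the St.~Venant wave satisfies {\rm(D1)--(D3)} and {\rm(H1)}, then the
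Navier--Stokes wave satisfies {\rm(D1)}, {\rm(D3)} and {\rm(H1)}, and all its
eigenvalues obey
\begin{equation}\label{D2}
\re\lambda\le-\theta\,\frac{\xi^2+\min\{1,|\lambda|^2\}}{1+\eps|\lambda|}\,.
\end{equation}
As $\rho\to0$, the Taylor coefficients of the two critical eigenvalues
$\lambda_j(\xi)$ converge to their St.~Venant values. This includes the
modulation speeds and diffusion coefficients.
\item[(ii)] If the St.~Venant wave is spectrally unstable, so is the Navier--Stokes
wave.
\end{enumerate}
\end{theorem}

Only marginal waves are left undecided, namely those that have no unstable
spectrum but fail one of the four conditions. Theorem~\ref{t:main} follows from a
description of the spectrum in two regimes.

\begin{theorem}[Bounded frequencies]\label{t:low}
Let $\mathcal K\subset\C^2$ be a closed ball. For $\rho$ small there are functions
$\Delta_0$ and $\Delta$, holomorphic in $(\lambda,\xi)$ near $\mathcal K$, whose
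zeros in $\lambda$ are, with algebraic multiplicity, the eigenvalues of the
St.~Venant wave and of the Navier--Stokes wave respectively. The function
$\Delta_0$ depends only on $\mathcal K$ and the St.~Venant wave, and
$\Delta\to\Delta_0$ uniformly on $\mathcal K$ as $\rho\to0$. If
$(0,0)\in\mathcal K$, then $\Delta$ and its differential vanish at $(0,0)$.
\end{theorem}

To describe the remaining eigenvalues, let $T$ be the time that a surface particle
takes to cross one period in the co-moving frame, and put
$\omega_n=(2\pi n+\xi)/T$. Define
\begin{equation}\label{d}
N(K)=\frac{2\sinh^2K}{K(K+\sinh K\cosh K)},\qquad
d(z)=\frac{\int_0^{L_0}h_0^2\,N(zh_0^2/m_0)\,dx}{\nu F^2\int_0^{L_0}h_0\,dx}.
\end{equation}
Since $N(0)=1$ and $N(K)\sim2/|K|$ at infinity, $d(z)$ is positive and comparable
to $\jb z^{-1}=(1+z^2)^{-1/2}$. Let $a=1+\sup d$.

\begin{theorem}[High frequencies]\label{t:high}
For every St.~Venant roll-wave there are $\rho_0,R,C>0$, with
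$C(\rho_0+2/R)\le\frac12$, such that the following holds for $\rho\le\rho_0$ and all
$\xi$. Each Navier--Stokes eigenvalue with $|\lambda|\ge R$ and $\re\lambda\ge-a$
lies in one of the discs
\begin{equation}\label{discs}
\big|\lambda-i\omega_n+d(\eps\omega_n)\big|
\le C\big(\rho+|\omega_n|^{-1}\big)\,d(\eps\omega_n),\qquad |\omega_n|\ge R/2 .
\end{equation}
Each such disc with $|\omega_n|\ge R$ contains exactly one eigenvalue, and it is
simple.
\end{theorem}

Thus short waves never destabilize a roll-wave in a thin layer. The theorem also
shows that the factor $1+\eps|\lambda|$ in \eqref{D2} cannot be removed.

\subsubsection{The weakly unstable limit}
Theorems~\ref{t:exist} and~\ref{t:main} and Proposition~\ref{p:onset} give at once
the following unconditional statement.

\begin{corollary}[Stability region near onset]\label{c:onset}
Let $X$ and $F=2+\delta^2$ be as in Proposition~\ref{p:onset}. For
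$0<\eps<\eps_0(X,\nu,\delta)$, system \eqref{NS} has a roll-wave whose period tends,
as $\eps\to0$, to $\nu^{1/2}\delta^{-1}X(1+O(\delta^2))$. It is spectrally stable in
the sense of Theorem~{\rm\ref{t:main}(i)} if $X\in(X_l,X_r)$, and spectrally
unstable if $X\in[X_{\min},X_l)\cup(X_r,X_{\max}]$.
\end{corollary}

\subsection{Discussion and open problems}
The mechanism behind Theorem~\ref{t:high} is as follows. A short ripple carried by
the surface is damped by gravity, at a rate that vanishes with its wavelength. It
is also amplified or damped by the stretching of the underlying flow. For a large
roll-wave this second effect is of order one at all wavelengths, so locally it can
far exceed the first. Along a particle path, however, the wavelength of the ripple
is inversely proportional to the local depth. The stretching term is therefore, to
leading order, the time derivative of a function of the depth, and it averages to
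zero. Rodrigues and Zumbrun \cite{RZ} found a related cancellation for \eqref{SV},
and we borrow from them the use of a periodic exponential weight. For \eqref{NS},
every error must be shown to be smaller than a damping that tends to zero. We do
this by testing the equations against a single explicit wave packet, whose stress
is made exactly divergence free by means of an Airy function.

The results have limits. They concern two-dimensional flow with the friction law
and scaling that lead to \eqref{SV}; a no-slip bottom leads to other long-wave
models. In Corollary~\ref{c:onset}, $\eps$ is small depending on $\delta$. Away from
onset the passage from \eqref{SV} to \eqref{NS} is rigorous, but the stable band of
\cite{BJNRZ} to which it applies is numerical. Finally, we prove spectral stability
only. By Theorem~\ref{t:high} there is no spectral gap at high frequencies, just as
for a flat layer without surface tension \cite{GT}. Nonlinear stability therefore
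does not follow from the method of \cite{JZN}, and we leave it open.

\subsection{Plan of the paper}
Section~\ref{s:exist} collects estimates in thin domains and proves
Theorem~\ref{t:exist}. In Section~\ref{s:setup} we put the spectral problem in weak
form. Section~\ref{s:high} locates the large eigenvalues. Section~\ref{s:low}
compares the remaining ones with those of \eqref{SV} and completes the proof of
Theorem~\ref{t:main}.

\section{Existence of Navier--Stokes roll-waves}\label{s:exist}

\subsection{Estimates in thin domains}
Let $h$ be periodic and positive, with $1/h$ bounded and $h$ bounded in $C^3$. Let
$\Omega$ be one period of $\{0<y<\eps h(x)\}$, with top $\Sigma$ and bottom
$\Sigma_0$. All functions are periodic up to a factor $e^{i\xi}$. In $\Omega$ we use
the averaged norms
\[
(f,g)=\eps^{-1}\int_\Omega f\cdot\bar g,\qquad \|f\|_0^2=(f,f),\qquad
\|f\|_1^2=\|f\|_0^2+\|\nabla f\|_0^2 .
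\]
For functions of one variable we set $|f|_r=\|(1-\eps^2\pa_x^2)^{r/2}f\|_{L^2}$. By
interpolation and duality, multiplication by a $C^1$ function and $C^2$ changes of
variable are bounded for $|\cdot|_{\pm1/2}$, uniformly in $\eps$.

\begin{lemma}\label{l:thin}
Let $\dv\bv=0$ in $\Omega$ and $v_2=0$ on $\Sigma_0$, and put
$J=\eps^{-1}\int_0^{\eps h}v_1\,dy$. Then, for $\eps$ small,
\begin{align}
&\|\nabla\bv\|_0\lesssim\|D\bv\|_0,\label{korn}\\
&|\bv|_{1/2}+|\bv'|_{-1/2}\lesssim\|\bv\|_1,\qquad
 |\bv|_0^2\lesssim\|\bv\|_0\|\bv\|_1&&\text{on $\Sigma$ and on $\Sigma_0$},
 \label{trace}\\
&|\eps^{-1}\bv\cdot\bn|_{1/2}+|J'|_{1/2}\lesssim\|\bv\|_1&&\text{on }\Sigma,
 \label{normal}\\
&\big\|\sup\nolimits_y|\bv-(J/h,0)|\big\|_{L^2_x}\lesssim\eps\|\bv\|_1 .\label{plug}
\end{align}
\end{lemma}

\begin{proof}
Extend $v_1$ evenly and $v_2$ oddly across $y=0$, and cut the doubled domain into
cells of width comparable to $\eps$. After dilation the cells have bounded diameter
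and are star-shaped with respect to balls of fixed radius. Korn's second inequality
therefore holds on them with a uniform constant \cite{KO}. The vorticity is odd in
$y$, so it has mean zero on each cell. This proves \eqref{korn}.

Next put $y=\eps h(x)\zeta$. Then $\|f\|_1^2$ is comparable to $\sum_qE_q$, where $q$
runs over the Fourier frequencies in $x$ and
$E_q=\int_0^1(\jb q^2|\hat f|^2+\eps^{-2}|\hat f_\zeta|^2)\,d\zeta$. The inequality
$\sup|\hat f|^2\lesssim\|\hat f\|^2+\|\hat f\|\|\hat f_\zeta\|$ on $(0,1)$ gives
$\jb q^2\sup|\hat f|^2\lesssim\jb{\eps q}E_q$, and \eqref{trace} follows. If $f=0$ at
$\zeta=0$, then
$|\hat f(1)|^2\lesssim\min\{\|\hat f_\zeta\|^2,\|\hat f\|\|\hat f_\zeta\|\}$, so
$\jb{\eps q}|\hat f(1)|^2\lesssim\eps^2E_q$. We apply this to $v_2$ and use
$J'=h'v_1-\eps^{-1}v_2$ on $\Sigma$ to get \eqref{normal}. Estimate \eqref{plug}
follows by integrating $\pa_y\bv$ in $y$.
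\end{proof}

\subsection{Transversality of St.~Venant profiles}
Allowing the speed and the period to vary, we write the profile equation on $\T$ as
$\cP(h,c,k)=0$, where
\begin{equation}\label{P}
\cP(h,c,k)=-\nu k^2(hU')'+khUU'+kF^{-2}hh'-h+(c+U)^2,\qquad U=-m_0/h .
\end{equation}
Its derivative $\ell=D_h\cP(h_0,c_0,1):H^1(\T)\to H^{-1}(\T)$ is Fredholm of index
zero.

\begin{lemma}\label{l:trans}
Every St.~Venant roll-wave has $m_0>0$ and $u_0>0$. The range of $\ell$, together
with $\pa_c\cP$ and $\pa_k\cP$, spans $H^{-1}(\T)$.
\end{lemma}

\begin{proof}
With $r=\log h_0$ and $u_0=c_0-m_0e^{-r}$, a traveling wave of \eqref{SV} solves
\[
\nu m_0r''+\beta(r)r'+e^r-|u_0|u_0=0,\qquad \beta(r)=m_0^2e^{-r}-F^{-2}e^{2r}.
\]
If $m_0=0$, this is a first-order equation and has no nonconstant periodic solution.
If $m_0<0$, then $e^r-|u_0|u_0$ is strictly increasing in $r$, yet it is nonpositive
at the maximum of $r$ and nonnegative at the minimum. Hence $m_0>0$. At the minimum
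of $r$ we then have $|u_0|u_0\ge e^r$. Since $u_0$ increases with $r$, it is positive.

Write $-\ell(h_0z)=\tilde\ell z=\nu m_0z''+(\beta z)'+(e^r-2m_0u_0e^{-r})z$. Then
$\tilde\ell r'=0$, $\pa_k\cP=-\tilde\ell(xr')$ and $\pa_c\cP=2u_0$. Suppose that
$w\ne0$ is a real periodic solution of $\tilde\ell^*w=0$ orthogonal to both
$\pa_k\cP$ and $\pa_c\cP$. Green's formula gives
\[
0=\int_0^{L_0}w\,\tilde\ell(xr')\,dx=L_0\big[\nu m_0(wr''-w'r')+\beta wr'\big]_{x=0}.
\]
Let $E=\exp\big((\nu m_0)^{-1}\int_0^x\beta(r)\big)$. The function $Er'$ also solves
the adjoint equation, and the last identity says that its Wronskian with $w$
vanishes. So $w$ is a multiple of $Er'$, and $E$ is periodic. Thus $\beta(r)$ has mean
zero, and $\beta(r_*)=0$ for some value $r_*$ of $r$. Put
$G(r)=\int_{r_*}^r(c_0-m_0e^{-s})\,ds$. On the range of $r$, $G$ increases and $\beta$
decreases, so $\beta G<0$ except at $r_*$. Therefore
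\[
\nu m_0\int_0^{L_0}Er'u_0\,dx=\nu m_0\int_0^{L_0}E\,(G(r))'\,dx
=-\int_0^{L_0}E\beta G\,dx>0 .
\]
This contradicts the orthogonality of $w$ to $\pa_c\cP$.
\end{proof}

\subsection{Lifting of profiles: proof of Thm.~\ref{t:exist}}
We take $m=m_0$ and use the streamline height $H$ as the only unknown, following
Dubreil-Jacotin \cite{DJ}. Let $V$ and $\sX$ be the spaces defined by \eqref{norms}.
Let $\sY$ be the space of functionals whose $x$-derivatives of order at most $10$
belong to $V'$. We use repeatedly that, for $\varphi\in V$,
\begin{equation}\label{Vbounds}
\|\nabla\varphi\|_{L^2_xL^\infty_\zeta}+\|\varphi(\cdot,1)\|_{H^1}
\lesssim\|\varphi\|_V,\qquad
\|\varphi_\zeta-\varphi(\cdot,1)\|_{L^2_xL^\infty_\zeta}\lesssim\eps\|\varphi\|_V .
\end{equation}

\emph{Step 1: formulation.} Under the map $(x,\zeta)\mapsto(x/k,\eps H(x,\zeta))$,
the physical derivatives become $D_1$ and $\eps^{-1}D_2$, where
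\[
D_1=k\big(\pa_x-H_xH_\zeta^{-1}\pa_\zeta\big),\qquad D_2=H_\zeta^{-1}\pa_\zeta .
\]
With $\psi=-m_0\zeta$, the field $\bU=(D_2\psi,-\eps D_1\psi)$ is divergence free and
tangent to both boundaries. Set $Q_1=D_1D_2$ and $Q_2=\eps^{-1}D_2^2-\eps D_1^2$. We
test the steady momentum equation with $(D_2\varphi,-\eps D_1\varphi)$,
$\varphi\in V$, use the stress conditions, and divide by $\eps/k$. As long as
$c+D_2\psi>0$ on the bottom, the result is $\cF(H,c,k)=0$, where
\begin{align*}
\cF[\varphi]={}&\iint\mu\,\big(4\,Q_1\psi\,Q_1\varphi+Q_2\psi\,Q_2\varphi\big)
 H_\zeta\,dx\,d\zeta\\
&-m_0k\iint\big((D_2\psi)_xD_2\varphi+\eps^2(D_1\psi)_xD_1\varphi\big)\,dx\,d\zeta\\
&+\int(kF^{-2}H_x-1)\,\varphi\big|_{\zeta=1}\,dx
 +\int(c+D_2\psi)^2D_2\varphi\big|_{\zeta=0}\,dx .
\end{align*}

Each $Q_i\varphi$ is a linear combination of the components of $\bd\varphi$ and of
$\varphi_\zeta\,\bd H$, with coefficients smooth in $(\nabla H,k,\eps)$ for
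$H_\zeta>0$. The norm of $\sX$ controls $\nabla H$ in the Banach algebra
$H^{10}(\T;H^1(0,1))$. It controls $\bd H$ in $H^{10}(\T;L^2(0,1))$, which is a module
over this algebra. Hence $\cF[\varphi]$ is a sum of integrals of $\bd\varphi$ against
elements of $H^{10}(\T;L^2)$, of $\nabla\varphi$ against elements of
$H^{10}(\T;L^1)$, and of the traces of $\varphi$ and $\varphi_\zeta$ against elements
of $H^{10}(\T)$. These elements are smooth functions of $(H,c,k)$. By
\eqref{Vbounds}, $\cF$ is a $C^2$ map into $\sY$ from a ball of fixed radius about
$(\zeta h_0,c_0,1)$ in $\sX\times\R^2$, with bounds independent of $\eps$.

\emph{Step 2: the residual.} Let $H=\zeta h(x)$ with $h$ smooth. Then $D_2\psi=U$,
$Q_1\psi=kU'$, and $Q_2\psi=-\eps D_1^2\psi$ is $\eps$ times a smooth function.
Moreover
\[
\int_0^1Q_1\varphi\,d\zeta=k\Big(\frac{\varphi(\cdot,1)}h\Big)'
-\frac{kh'}{h^2}\int_0^1\zeta\varphi_{\zeta\zeta}\,d\zeta,\qquad
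\varphi_\zeta(\cdot,0)=\varphi(\cdot,1)-\int_0^1(1-\zeta)\varphi_{\zeta\zeta}\,d\zeta .
\]
Since $\nu=4\mu$, it follows that
\begin{equation}\label{resid}
\cF(\zeta h,c,k)[\varphi]=\int\cP(h,c,k)\,\frac{\varphi(\cdot,1)}h\,dx
+\eps\iint\gamma\cdot(\bd\varphi,\nabla\varphi)\,dx\,d\zeta ,
\end{equation}
where $\gamma$ is a smooth function of $(\zeta,h,h',h'',c,k,\eps)$. In particular
$\|\cF(\zeta h_0,c_0,1)\|_\sY\lesssim\eps$.

\emph{Step 3: the linearization.} Let $\cL=D_H\cF(\zeta h_0,c_0,1)$, and write
$\delta$ for the variation in the direction $G$. Differentiation gives, pointwise,
\begin{align*}
\delta(Q_1\psi)&=(m_0/h_0)\,Q_1G+O(|G_\zeta|),\\
\delta(Q_2\psi)&=(m_0/h_0)\,Q_2G+\eps\,O(|\nabla G|),\\
\delta(Q_1\varphi)&=O\big(|G_\zeta||\bd\varphi|+(|G_\zeta|+|\bd G|)|\varphi_\zeta|
 +\eps|G_x||\bd\varphi|\big),
\end{align*}
and $\|\delta(Q_2\varphi)\|_{L^1}\lesssim\|G\|_V\|\varphi\|_V$. In $\cL$ the last
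quantity is multiplied by $Q_2\psi=O(\eps)$. The terms of $\cF$ not containing $\mu$
involve only first derivatives of $\varphi$, and $\varphi_x$ appears there with a
factor $\eps^2$. Using \eqref{Vbounds} for the traces, we find
\[
\cL G[\varphi]=\mu m_0\iint(4\,Q_1G\,Q_1\varphi+Q_2G\,Q_2\varphi)
+O\big(\|G_\zeta\|_{L^2}\|\varphi\|_V+\|G\|_V\|\varphi_\zeta\|_{L^2}
+\eps\|G\|_V\|\varphi\|_V\big).
\]
We apply \eqref{korn} to the field $(D_2G,-\eps D_1G)$ and use \eqref{Vbounds} again.
For $\eps$ small this gives
\begin{equation}\label{garding}
\|G\|_V^2\lesssim\cL G[G]+C\|G(\cdot,1)\|_{L^2}^2 .
\end{equation}
In particular $\cL:V\to V'$ is Fredholm of index zero.

Now let $G_\eps$ be bounded in $V$ as $\eps\to0$, with
$G_\eps(\cdot,1)\rightharpoonup\eta$ in $H^1$. We claim that, for smooth $w$,
\begin{equation}\label{consist}
\cL G_\eps[\zeta h_0w]\to\jb{\ell\eta,w}.
\end{equation}
For this test function both $Q_2\psi$ and $Q_2\varphi$ are $O(\eps)$. So the term
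$Q_2\psi\,Q_2\varphi$ contributes $O(\eps)$, and so does the term with the factor
$\eps^2$. The other terms depend on $G_\eps$ only through $\pa_\zeta G_\eps$, its first
derivatives, its trace at $\zeta=0$, and $\pa_xG_\eps(\cdot,1)$. By \eqref{Vbounds}
these converge weakly to the corresponding quantities for $G=\zeta\eta$. For that $G$
the value is found by differentiating \eqref{resid} in $h$. Since
$\cP(h_0,c_0,1)=0$, this proves \eqref{consist}.

By Lemma~\ref{l:trans} there is a subspace $\Pi\subset\R^2$, with
$\dim\Pi=\dim\ker\ell$, such that $(\eta,\pi)\mapsto\ell\eta+D_{(c,k)}\cP\,\pi$ is
bijective on $(\ker\ell)^\perp\times\Pi$. Consider
\[
\cL^\Pi(G,\pi)=\cL G+D_{(c,k)}\cF\,\pi,\qquad G(\cdot,1)\perp\ker\ell,\quad\pi\in\Pi .
\]
It has index zero as a map into $V'$, and it is bounded below uniformly for small
$\eps$. Otherwise there would be unit vectors $(G_\eps,\pi_\eps)$, with $\eps\to0$,
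whose images tend to zero. By \eqref{resid} and \eqref{consist}, $\pi_\eps\to0$ and
$G_\eps(\cdot,1)\to0$ in $L^2$. Then \eqref{garding} gives $\|G_\eps\|_V\to0$, a
contradiction.

The coefficients of $\cL$, as a bilinear form in $(\bd G,\nabla G)$,
$(\bd\varphi,\nabla\varphi)$ and the traces, have $x$-derivatives bounded uniformly in
$\eps$. Applying \eqref{garding} to difference quotients therefore gives
\[
\|\pa_x^jG\|_V\lesssim\|\pa_x^j(\cL G)\|_{V'}+\sum_{i<j}\|\pa_x^iG\|_V,\qquad
1\le j\le10 .
\]
So the inverse of $\cL^\Pi$ is uniformly bounded from $\sY$ to $\sX\times\Pi$.

\emph{Step 4: conclusion.} By Steps 1--3 and the contraction principle, $\cF$ has a
zero within $O(\eps)$ of $(\zeta h_0,c_0,1)$. For it, $H_\zeta>0$ and
$c+D_2\psi=u_0+O(\eps)>0$. Thus $\bU\in H^1\cap L^\infty$ is a weak solution of
\eqref{NS} below a $C^{10}$ surface, the pressure being given by de Rham's theorem.
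Regularity theory for the Stokes system with traction and slip conditions
\cite{ADN,SS} shows that $\bU\in C^{l,\alpha}$ whenever $h\in C^{l,\alpha}$, $l\ge2$.
The relation $\eps h'=U_2/U_1$ on the surface then gives $h\in C^{l+1,\alpha}$. Hence
the solution is smooth. \qed

\section{Stability of Navier--Stokes roll-waves}

\subsection{The spectral problem}\label{s:setup}
Let $(\bU,h)$ be a traveling wave with $\rho$ small, and let $\sT_*$ be its stress
tensor. We compare functions of periods $L$ and $L_0$ through the dilation
$x\mapsto kx$, without further mention. On $\Sigma$ let $s$ be arclength,
$\bN=(-\eps h',1)$, and $\bt,\bn$ the unit tangent and normal. Thus
$\pa_s\bt=\kappa\bn$, with curvature $\kappa=O(\eps)$, and $\bU=-W\bt$ with $W>0$.
The bounds of Step 1 above, and the values computed in Step 2, give
\begin{equation}\label{base}
\begin{gathered}
\|h-h_0\|_{C^{10}}+\|W+U_0\|_{C^9}+\|U_1-U_0\|_{L^\infty}\lesssim\rho,\qquad
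\|U_2\|_{L^\infty}\lesssim\eps,\\
\sup_x\ \eps^{-1}\int_0^{\eps h}\big|\nabla\bU-\diag(U_0',-U_0')\big|^2dy
\lesssim\rho^2 .
\end{gathered}
\end{equation}
Perturbations $e^{\lambda t}(\bv,P,\eta)$ of velocity, pressure and $h$ solve
\begin{equation}\label{NSlin}
\begin{aligned}
&\lambda\bv+\bU\cdot\nabla\bv+\bv\cdot\nabla\bU=\dv\sT[\bv,P],\qquad\dv\bv=0
 &&\text{in }\Omega,\\
&\sT[\bv,P]\bN+\eps\eta\,(\pa_y\sT_*)\bN-\eps\eta'\,\sT_*\mathbf e_1=0,\qquad
 \lambda\eta+(U_1\eta+J)'=0&&\text{on }\Sigma,\\
&v_2=0,\qquad\mu\,\pa_yv_1=2\eps u_1v_1&&\text{on }\Sigma_0,
\end{aligned}
\end{equation}
where $J$ is as in Lemma~\ref{l:thin} and $u_1=c+U_1$.

Let $\bw$ be divergence free, with $w_2=0$ on $\Sigma_0$ and the same Floquet exponent
as $\bv$. Integrating by parts along $\Sigma$, where
$\sT_*\mathbf e_2=\eps h'\sT_*\mathbf e_1$, we get
\[
\int\sT[\bv,P]\bN\cdot\bar\bw\,dx
=-\eps\int\eta\,\big(\dv\sT_*\cdot\bar\bw+\sT_*:\nabla\bar\bw\big)\,dx .
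\]
On $\Sigma$ we have $\dv\sT_*=W\pa_s(W\bt)-\bg$. Also
$\sT_*=-\nu W_s\,\bt\otimes\bt$, because $\sT_*\bn=0$ and $\dv\bU=0$. Put
$\varrho=\eta/|\bN|$, and write $w_t=\bw\cdot\bt$ and $w_n=\bw\cdot\bn$. Then
\eqref{NSlin} is equivalent to
\begin{align}
&\lambda(\bv,\bw)+\fa(\bv,\bw)+\fb(\bv,\bw)+\fc(\varrho,\bw)=0
 \quad\text{for all such }\bw,\label{weak}\\
&\lambda\varrho-\pa_s(W\varrho)=\eps^{-1}v_n ,\label{kin}
\end{align}
where
\begin{gather*}
\fa(\bv,\bw)=2\mu(D\bv,D\bw),\qquad
\fb(\bv,\bw)=(\bU\cdot\nabla\bv+\bv\cdot\nabla\bU,\bw)
 +\int_{\Sigma_0}2u_1v_1\bar w_1\,dx,\\
\fc(\varrho,\bw)=\int_\Sigma\varrho\,\big(-\nu W_s\,\pa_s\bar w_t+A\,\bar w_t
 +B\,\eps^{-1}\bar w_n\big)\,ds,\\
A=WW_s-\bg\cdot\bt,\qquad
B=\eps\big(\kappa W^2+\nu\kappa W_s-\bg\cdot\bn\big)=F^{-2}+O(\eps^2).
\end{gather*}
The functions $A$ and $B$ are bounded in $C^7$. By \eqref{base} and
Lemma~\ref{l:thin},
\begin{equation}\label{forms}
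\begin{gathered}
|\fb(\bv,\bw)|\lesssim\|\bv\|_1\big(\|\bw\|_0+\|\bw\|_{L^2(\Sigma_0)}\big),\qquad
|\fb(\bv,\bv)|\lesssim\|\bv\|_1\|\bv\|_0,\\
|\fc(\varrho,\bw)|\lesssim|\varrho|_{1/2}\|\bw\|_1 .
\end{gathered}
\end{equation}

\subsection{Estimate on possible unstable eigenvalues: proof of
Thm.~\ref{t:high}}\label{s:high}

\subsubsection{Reduction to the surface}
Let $\re\lambda\ge-a$ and $|\lambda|\ge R_0$, with $R_0$ large. Then
$|\arg\lambda|\le3\pi/4$. By \eqref{korn} and \eqref{forms},
\[
\big|\lambda\|\bv\|_0^2+\fa(\bv,\bv)+\fb(\bv,\bv)\big|
\gtrsim|\lambda|\,\|\bv\|_0^2+\|\bv\|_1^2 .
\]
By the Lax--Milgram lemma, \eqref{weak} determines $\bv$ from $\varrho$,
holomorphically in $\lambda$. Put $\cN(\lambda)\varrho=\eps^{-1}v_n$. Then
\begin{equation}\label{Nbound}
|\cN(\lambda)\varrho|_{1/2}\lesssim\|\bv\|_1\lesssim|\varrho|_{1/2},
\end{equation}
and the spectral problem reduces, with multiplicities, to
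\begin{equation}\label{scalar}
\lambda\varrho-\pa_s(W\varrho)=\cN(\lambda)\varrho .
\end{equation}

Let $\vartheta=\int_0^sds/W$ be the travel time along $\Sigma$. It increases by $T$
over a period, so the functions $e^{i\omega_l\vartheta}$ are a Fourier basis for the
exponent $\xi$. Peetre's inequality gives, for $\omega=\omega_n$ and periodic $b$,
\begin{equation}\label{packet}
|e^{i\omega\vartheta}b|_{\pm1/2}\lesssim\jb{\eps\omega}^{\pm1/2}\|b\|_{C^1}.
\end{equation}

\subsubsection{The symbol of the surface operator}
Complex conjugation changes $(\lambda,\xi)$ into $(\bar\lambda,-\xi)$, so it suffices
to treat $\omega=\omega_n>0$. Define on $\Sigma$
\[
\hat h=h|\bN|,\qquad p=\omega/W,\qquad K=\eps\hat hp .
\]
These are the thickness of the layer along the normal (divided by $\eps$), the local
wave number, and the product of thickness and wave number. With $N$ as in \eqref{d},
put
\begin{equation}\label{sigma}
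\sigma=-W_s\,M(K)-\nu^{-1}B\hat h\,N(K),\qquad M(K)=\frac{2K}{K+\sinh K\cosh K}.
\end{equation}

\begin{proposition}\label{p:symbol}
Let $\re\lambda\ge-a$ and $R_0\le|\lambda|\le2\omega$. For every periodic $b\in C^3$,
the function $\tau=e^{i\omega\vartheta}b$ satisfies
\begin{equation}\label{symbol}
\Big|\int_\Sigma\big(\cN(\lambda)\varrho-\sigma\varrho\big)\,\bar\tau\,ds\Big|
\lesssim\omega^{-1}\jb{\eps\omega}^{-1/2}\,\|b\|_{C^3}\,|\varrho|_{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\|b\|_{C^3}=1$. Call a quantity \emph{negligible} if it is bounded as in
\eqref{symbol}. By \eqref{Nbound}, a bound with $\|\bv\|_1$ in place of
$|\varrho|_{1/2}$ suffices. We build an approximate Stokes flow $\bw$ driven by the
normal traction $\tau$, and insert it in \eqref{weak}.

\emph{Step 1: the flat layer.} For $0\le z\le K$ put
\begin{align*}
\Xi_K(z)&=\frac{\sinh K}{K+\sinh K\cosh K}\,
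 \big[(1+K\coth K)\cosh z-z\sinh z\big],\\
\Upsilon_K(z)&=\frac{\sinh K}{2(K+\sinh K\cosh K)}\,
 \big[(1+K\coth K)\sinh z-z\cosh z\big].
\end{align*}
With primes denoting $z$-derivatives, direct calculation gives
\begin{equation}\label{flat}
\begin{gathered}
\Xi''+\Xi=4\Upsilon',\qquad\Xi'=\Upsilon''+\Upsilon,\qquad
\Upsilon(0)=\Xi'(0)=\Xi'(K)=0,\\
\Xi(K)=1,\qquad4\Upsilon'(K)=M(K),\qquad4\Upsilon(K)=KN(K).
\end{gathered}
\end{equation}
For $Z\in\{\Xi,\Upsilon\}$, $0\le\zeta\le1$ and each $i,j$, we also have
\begin{equation}\label{decay}
\big|(K\pa_K)^i\big[Z_K^{(j)}(K\zeta)\big]\big|\lesssim e^{-K(1-\zeta)/2}.
\end{equation}
For $K\le1$ this holds because $Z$ is smooth in $(K,z)$. For $K\ge1$, note that $Z$ is
a combination of $(1+K\coth K-z)e^{z-K}$ and $(1+K\coth K+z)e^{-z-K}$. The coefficients
are bounded with all their $K\pa_K$-derivatives, and $K\coth K-K$ is exponentially
small.

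\emph{Step 2: the wave packet.} Parametrize the fluid by
\[
(s,\zeta)\mapsto\mathbf x(s)-\eps\hat h(s)(1-\zeta)\,\bn(s),\qquad0\le\zeta\le1,
\]
where $\mathbf x(s)$ is the point of $\Sigma$ with arclength $s$. For $\eps$ small this
is a diffeomorphism, and $\zeta=0$ is exactly $\Sigma_0$. With
$\Gamma=1+\eps\kappa\hat h(1-\zeta)$, the area element is
$\eps\hat h\Gamma\,ds\,d\zeta$. The derivatives in the directions $\bt(s)$ and $\bn(s)$
are
\[
e_1=\Gamma^{-1}\big(\pa_s+(1-\zeta)\hat h_s\hat h^{-1}\pa_\zeta\big),\qquad
e_2=(\eps\hat h)^{-1}\pa_\zeta .
\]

Let $G=\tau p^{-2}Z_K(K\zeta)$ with $Z\in\{\Xi,\Upsilon\}$. Then $e_2$ acts on $G$
exactly as $p\,\pa_z$. The operator $e_1$ acts as multiplication by $ip$, up to an
error smaller by a factor $\omega^{-1}$. Indeed, $\pa_s$ falling on the amplitude costs
$O(1)$ by \eqref{decay}, while $(1-\zeta)\pa_\zeta$ and $p(\Gamma-1)$ cost
$O(K(1-\zeta))$, which the exponential absorbs. The Hessian in the frame $(\bt,\bn)$
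differs from $(e_ie_jG)$ by $O(|\kappa||\nabla G|)$. Write
$\mathcal E=e^{-c_1\eps\omega(1-\zeta)}$, with $c_1>0$ small and fixed. We obtain
$|\nabla G|\lesssim\omega^{-1}\mathcal E$ and, in this frame,
\begin{equation}\label{hess}
\nabla^2G=\tau\begin{pmatrix}-Z&iZ'\\ iZ'&Z''\end{pmatrix}+O(\omega^{-1}\mathcal E).
\end{equation}
Note that $\|\mathcal E\|_0\lesssim\jb{\eps\omega}^{-1/2}$.

Now define a stream function $\Phi$, an Airy function $\chi$, and the associated
velocity and stress:
\[
\Phi=\frac{i\tau}{\mu p^2}\Upsilon_K(K\zeta),\quad
\chi=-\frac\tau{p^2}\Xi_K(K\zeta),\quad
\bw=(\Phi_y,-\Phi_x),\quad
\sS=\begin{pmatrix}\chi_{yy}&-\chi_{xy}\\-\chi_{xy}&\chi_{xx}\end{pmatrix}.
\]
The field $\bw$ is admissible in \eqref{weak}, since $\Phi=0$ on $\Sigma_0$. The tensor
$\sS$ is symmetric and $\dv\sS=0$ exactly. By \eqref{hess} and the two differential
equations in \eqref{flat},
\begin{equation}\label{dev}
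2\mu D\bw=\sS-\tfrac12(\operatorname{tr}\sS)\,\mathrm I+O(\omega^{-1}\mathcal E).
\end{equation}

\emph{Step 3: the viscous term.} By \eqref{dev}, $\dv\bv=0$ and the divergence theorem,
$\fa(\bv,\bw)$ equals, up to a negligible term,
\[
\eps^{-1}\int_\Sigma\bv\cdot\bar\sS\bn\,ds
+\eps^{-1}\int_{\Sigma_0}v_1\,\bar\chi_{xy}\,dx .
\]
On both boundaries $e_2\chi=0$, because $\Xi'(0)=\Xi'(K)=0$.

On $\Sigma_0$ it follows that $\nabla\chi$ is parallel to $\bt$, whose vertical
component is $O(\eps)$. So $\eps^{-1}\chi_y$ is $e^{i\omega\vartheta}$ times an
amplitude of size $\omega^{-1}e^{-c_1\eps\omega}$ in $C^1$. By \eqref{trace} and
\eqref{packet}, the bottom term is bounded by
$|\pa_xv_1|_{-1/2}\,|\eps^{-1}\chi_y|_{1/2}$ and is negligible.

On $\Sigma$ it follows that $\sS\bn=\chi_{ss}\bn-\kappa\chi_s\bt$, where
$\chi=-\tau p^{-2}$. After an integration by parts, the tangential term is bounded by
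\[
|\pa_s(\eps^{-1}\kappa v_t)|_{-1/2}\,|\chi|_{1/2}
\lesssim\omega^{-2}\jb{\eps\omega}^{1/2}\|\bv\|_1 .
\]
This is negligible, since $\jb{\eps\omega}\lesssim\omega$. Finally, $\chi_{ss}-\tau$ is
$e^{i\omega\vartheta}$ times an amplitude of size $\omega^{-1}$ in $C^1$. By
\eqref{normal} and \eqref{packet}, we conclude that
\begin{equation}\label{aterm}
\fa(\bv,\bw)=\int_\Sigma\eps^{-1}v_n\,\bar\tau\,ds+\text{negligible}.
\end{equation}

\emph{Step 4: the other terms.} We have $\bw=e^{i\omega\vartheta}\tilde\bw$, with
$|\tilde\bw|+|\pa_s\tilde\bw|\lesssim\omega^{-1}\mathcal E$. So $\fb(\bv,\bw)$ is
negligible, by \eqref{forms}. In $(\bv,\bw)$ we integrate by parts once in $s$ at fixed
$\zeta$, using $|\pa_s\bv|\lesssim|\nabla\bv|$. This gives
$|(\bv,\bw)|\lesssim\omega^{-2}\jb{\eps\omega}^{-1/2}\|\bv\|_1$, so $\lambda(\bv,\bw)$
is negligible too. On $\Sigma$, by \eqref{flat},
\[
w_t=e_2\Phi=\frac{i\tau}{\nu p}M(K),\qquad
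\eps^{-1}w_n=-\eps^{-1}\pa_s\Phi=-\pa_s\Big(\frac{i\tau}{\nu p}\,\hat hN(K)\Big).
\]
Hence $w_t$, $\ \pa_sw_t+\nu^{-1}\tau M$ and $\eps^{-1}w_n-\nu^{-1}\tau\hat hN$ are
each $e^{i\omega\vartheta}$ times an amplitude of size $\omega^{-1}$ in $C^1$. By
\eqref{packet},
\[
\fc(\varrho,\bw)=-\int_\Sigma\sigma\varrho\,\bar\tau\,ds+\text{negligible}.
\]
Inserting these estimates and \eqref{aterm} in \eqref{weak} proves \eqref{symbol}.
\end{proof}

\subsubsection{Averaging over a period}
The symbol $\sigma$ is real and uniformly bounded in $C^3$, but has no sign. Let
$\sigma_*=T^{-1}\int_0^T\sigma\,d\vartheta$ be its mean. We claim that
\begin{equation}\label{mean}
\sigma_*=-d(\eps\omega)+O\big(\rho\jb{\eps\omega}^{-1}\big).
\end{equation}
By \eqref{base}, $K=\eps\omega h_0^2m_0^{-1}(1+O(\rho))$ and
$d\vartheta=h_0m_0^{-1}(1+O(\rho))\,dx$. Moreover
$|M|+|N|+|KM'|+|KN'|\lesssim\jb K^{-1}$. So, up to an error
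$O(\rho\jb{\eps\omega}^{-1})$,
\[
T\sigma_*=\int_0^{L_0}M\Big(\frac{\eps\omega h_0^2}{m_0}\Big)\frac{h_0'}{h_0}\,dx
-\frac1{\nu F^2m_0}\int_0^{L_0}h_0^2\,N\Big(\frac{\eps\omega h_0^2}{m_0}\Big)\,dx .
\]
The first integrand is the derivative of a function of $h_0$, so its integral vanishes.
Since $T=m_0^{-1}\int_0^{L_0}h_0\,dx+O(\rho)$, this proves \eqref{mean}.

\begin{proof}[Proof of Theorem~\ref{t:high}]
Let $\lambda$ be an eigenvalue with $\re\lambda\ge-a$ and $|\lambda|$ large. Expand
$W\varrho$ in the basis $e^{i\omega_l\vartheta}$. As $W\pa_s=\pa_\vartheta$,
\eqref{Nbound} and \eqref{scalar} show that $|\lambda-i\omega_l|\lesssim1$ for some $l$.
So $\re\lambda$ is bounded. Let $\omega=\omega_n$ be a frequency nearest to
$\im\lambda$. We may assume $\omega>0$.

More generally, suppose that $\re\lambda\ge-a$, $|\lambda-i\omega|\lesssim1$,
$|\im\lambda-\omega|\le\pi/T$, and that $\varrho\ne0$ solves
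\begin{equation}\label{homotopy}
\lambda\varrho-\pa_s(W\varrho)-\sigma\varrho=t\,\big(\cN(\lambda)-\sigma\big)\varrho
\end{equation}
for some $t\in[0,1]$. We show that, for $\omega$ large,
\begin{equation}\label{loc}
|\lambda-i\omega-\sigma_*|\lesssim\omega^{-1}.
\end{equation}
The weight $E=\exp\int_0^\vartheta(\sigma-\sigma_*)\,d\vartheta$ is periodic, and
$E^{\pm1}$ are bounded in $C^3$. With $j=EW\varrho$ and
$f=EW(\cN(\lambda)-\sigma)\varrho$, equation \eqref{homotopy} reads
$(\lambda-\sigma_*-\pa_\vartheta)j=tf$. For the Fourier coefficients,
\[
(\lambda-\sigma_*-i\omega_l)\,j_l=tf_l,\qquad
\sum_l\jb{\eps\omega_l}|f_l|^2\le C_1^2\sum_l\jb{\eps\omega_l}|j_l|^2 ,
\]
the inequality coming from \eqref{Nbound}. The indices with
$|\lambda-\sigma_*-i\omega_l|>2C_1$ thus contribute at most a quarter of the last sum.
The remaining indices are bounded in number. Hence there is an $l$ with
\[
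|l-n|\lesssim1,\qquad|j_l|\gtrsim\jb{\eps\omega}^{-1/2}|\varrho|_{1/2}.
\]
Proposition~\ref{p:symbol}, with $b=Ee^{i(\omega_l-\omega)\vartheta}$, gives
$|f_l|\lesssim\omega^{-1}\jb{\eps\omega}^{-1/2}|\varrho|_{1/2}$. Therefore
$|\lambda-\sigma_*-i\omega_l|\lesssim\omega^{-1}$. Since $\sigma_*$ is real and
$|\im\lambda-\omega|\le\pi/T$, this forces $l=n$ for $\omega$ large. This proves
\eqref{loc}.

Now $\omega^{-1}\le(\omega^{-1}+\eps)\jb{\eps\omega}^{-1}$. So \eqref{loc} with $t=1$ and
\eqref{mean} give \eqref{discs} for some $C$. We then enlarge $R$ and reduce $\rho_0$ so
that $C(\rho_0+2/R)$ is as small as we please.

To count eigenvalues, consider the disc of radius $\min\{\frac12,\pi/T\}$ about
$i\omega+\sigma_*$. It contains the $n$th disc \eqref{discs}, and it lies in
$\{\re\lambda\ge-a\}$. Equation \eqref{homotopy} defines Fredholm operators
$H^{3/2}\to H^{1/2}$ of index zero, holomorphic in $\lambda$ and continuous in $t$. By
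\eqref{loc} they are invertible on the boundary circle. By the operator Rouch\'e theorem
\cite{GS}, the number of eigenvalues inside does not depend on $t$. For $t=0$ the
eigenvalues are $i\omega_l+\sigma_*$ and are simple, so this number is one.
\end{proof}

\subsection{Connection to the St.~Venant spectrum: proof of Thms.~\ref{t:low}
and~\ref{t:main}}\label{s:low}

\subsubsection{Compactness}
Write $\bv=\eps(\phi_y,-\phi_x)$ with $\phi=0$ on $\Sigma_0$, so that
$J=\phi|_\Sigma$. To obtain holomorphic dependence on $\xi$, we write $\phi$ and $\eta$ as
$e^{i\xi x/L}$ times periodic functions, and the stream function of $\bar\bw$ as
$e^{-i\xi x/L}$ times a periodic function. Let $\mathcal V$ be the space of periodic
stream functions vanishing on $\Sigma_0$, normed by $\|\bv\|_1$. Equation \eqref{weak} and
the equation $\lambda\eta+(U_1\eta+J)'=0$ define an operator
\[
\cA(\lambda,\xi):\ \mathcal X=\mathcal V\times H^{3/2}\ \longrightarrow\
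\mathcal Y=\mathcal V'\times H^{1/2},
\]
polynomial in $(\lambda,\xi)\in\C^2$. We use the norm $|\eta|_{1/2}+|\eta'|_{1/2}$ on
$H^{3/2}$ and $|\cdot|_{1/2}$ on $H^{1/2}$. Then $\cA$ is bounded uniformly on
$\mathcal K$. In the same way, \eqref{SVlin} defines
$\cA_0(\lambda,\xi):H^1\times H^1\to H^{-1}\times L^2$, acting on $(v,\eta)$. Both
operators are affine in $\lambda$. The multiplicity of an eigenvalue in the sense of
\cite{GS} is the dimension of its generalized eigenspace.

\begin{lemma}\label{l:compact}
For $\rho$ small and $(\lambda,\xi)\in\mathcal K$, the operator $\cA$ is Fredholm of index
zero, and every $Z=(\phi,\eta)\in\mathcal X$ satisfies
\begin{equation}\label{apriori}
\|Z\|_{\mathcal X}\lesssim\|\cA Z\|_{\mathcal Y}+|J|_0+|\eta|_0 .
\end{equation}
Consider a sequence of waves with $\rho\to0$, a convergent sequence $(\lambda,\xi)$, and a
bounded sequence $Z$. Along a subsequence, $(J/h,\eta)$ converges weakly in $H^1$ to some
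$(v,\eta_*)$. The second component of $\cA Z$ then converges weakly to that of
$\cA_0(v,\eta_*)$. The first, evaluated at the stream function $\eps^{-1}yw(x)$ with $w$
smooth, converges to the first component of $\cA_0(v,\eta_*)$ evaluated at $w$.
\end{lemma}

\begin{proof}
The exponential factors change $\fa$ only by
$O(\|\bv\|_0\|\bw\|_1+\|\bv\|_1\|\bw\|_0)$. So \eqref{korn} and \eqref{forms} give
\[
\|\bv\|_1\lesssim\|\cA Z\|_{\mathcal Y}+\|\bv\|_0+|\eta|_{1/2}.
\]
Since $U_1$ is bounded away from zero, the second equation and \eqref{normal} give
\[
|\eta'|_{1/2}\lesssim\|\cA Z\|_{\mathcal Y}+|\eta|_{1/2}+\|\bv\|_1 .
\]
Also $\|\bv\|_0\lesssim|J|_0+\eps\|\bv\|_1$ by \eqref{plug}, and
$|\eta|_{1/2}\lesssim|\eta|_0+\eps^{1/2}|\eta'|_0$. This proves \eqref{apriori}. For fixed
$\eps$, $\cA$ is a compact perturbation of a triangular operator whose diagonal entries
are a coercive form and $U_1\pa_x$. So it has index zero.

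Along the sequence, $J$ and $\eta$ are bounded in $H^1$, which gives the subsequence. The
limit of the second component is clear. For the first, the test field is
$\bar\bw=(w,-yw')$, and $D\bar\bw=\diag(w',-w')+O(\eps)$. By \eqref{plug},
\[
\eps^{-1}\int_0^{\eps h}\pa_xv_1\,dy=J'-h'v_1|_\Sigma\ \rightharpoonup\ h_0v' .
\]
Together with \eqref{base} and \eqref{plug}, this yields
\begin{align*}
\fa(\bv,\bw)&\to\nu\int h_0v'w'\,dx,\\
\lambda(\bv,\bw)+\fb(\bv,\bw)&\to\int\big[h_0\big(\lambda v+(U_0v)'\big)+2u_0v\big]w\,dx,\\
\fc(\varrho,\bw)&\to\int\eta_*\big[\nu U_0'w'+(U_0U_0'-1)w-F^{-2}h_0w'\big]\,dx .
\end{align*}
The sum is the weak form of the first line of \eqref{SVlin}.
\end{proof}

\subsubsection{A determinant}
We use a standard finite-rank reduction. For $\Lambda$ large, the operator
$\cA_0+\Lambda\diag(h_0^2,1)$ is invertible near $\mathcal K$. Indeed, it has index zero,
and pairing with $(\bar v,\bar\eta)$ shows that it is injective. Let $\cR Z$ be the vector
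of Fourier coefficients of order at most $n$ of the periodic parts of $(J,\eta)$. Given
such a vector, let $(f_1,f_2)$ be the corresponding trigonometric polynomials, and let
$\cI$ send it to the element $\big(\phi\mapsto\int f_1\,\phi|_\Sigma\,dx,\ f_2\big)$ of
$\mathcal Y$. Define $\cR_0$ and $\cI_0$ likewise, with $J=h_0v$ and with $h_0w$ in place
of $\phi|_\Sigma$. As $n\to\infty$, $\cI_0\cR_0\to\diag(h_0^2,1)$ in norm, as maps from
$H^1\times H^1$ to $L^2\times L^2$. We fix $n$ so large that
$\cA_0^\sharp=\cA_0+\Lambda\cI_0\cR_0$ is invertible near $\mathcal K$, and put
$\cA^\sharp=\cA+\Lambda\cI\cR$.

\begin{proof}[Proof of Theorem~\ref{t:low}]
For $\rho$ small, $\cA^\sharp$ has a uniformly bounded inverse on $\mathcal K$. If not,
there would be unit vectors $Z$ with $\cA^\sharp Z\to0$ along a sequence $\rho\to0$. By
Lemma~\ref{l:compact} their limit lies in $\ker\cA_0^\sharp=\{0\}$. So $J$ and $\eta$ tend
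to zero in $L^2$, contradicting \eqref{apriori}. The same lemma now shows that
\[
\mathsf M:=\mathrm I-\Lambda\cR(\cA^\sharp)^{-1}\cI\ \longrightarrow\
\mathsf M_0:=\mathrm I-\Lambda\cR_0(\cA_0^\sharp)^{-1}\cI_0
\]
uniformly on $\mathcal K$. Let $\Delta=\det\mathsf M$ and $\Delta_0=\det\mathsf M_0$. Since
$\cA=\cA^\sharp(\mathrm I-\Lambda(\cA^\sharp)^{-1}\cI\cR)$, the zeros of $\Delta$ are the
eigenvalues of $\cA$, with multiplicity \cite{GS}. The same holds for $\Delta_0$.

It remains to study $\Delta$ at the origin. Let $\eps\psi$ be the stream function of $\bU$
that vanishes on $\Sigma_0$. By translation invariance, $Z_*=(\psi_x,h')$ lies in the
kernel of $\cA(0,0)$. Let $Y_*$ be the functional that integrates the second component over
a period. Then $Y_*\cA(0,0)=0$, which is conservation of mass. For $Z_*$ we have
$U_1\eta+J=(\psi|_\Sigma)'=0$. Hence, for all $(\lambda,\xi)$,
\begin{equation}\label{double}
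Y_*\cA(\lambda,\xi)Z_*=\lambda\int_0^Lh'\,dx=0 .
\end{equation}
At the origin, $Z_*=\Lambda(\cA^\sharp)^{-1}\cI\cR Z_*$ and
$Y_*=\Lambda Y_*\cI\cR(\cA^\sharp)^{-1}$. So $\cR Z_*$ and $Y_*\cI$ are nonzero right and
left null vectors of $\mathsf M(0,0)$. Thus $\Delta(0,0)=0$, and the adjugate of
$\mathsf M(0,0)$ is a multiple, possibly zero, of $(\cR Z_*)(Y_*\cI)$. By Jacobi's formula,
$d\Delta(0,0)$ is a multiple of
\[
Y_*\cI\ d\mathsf M\ \cR Z_*=\Lambda^{-1}\,Y_*\,d\cA\,Z_* ,
\]
which vanishes by \eqref{double}.
\end{proof}

\subsubsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The operator $\cA_0(\lambda,\xi)$ is invertible for large real $\lambda$, so the zeros of
$\Delta_0(\cdot,\xi)$ are isolated. Part (ii) thus follows from Theorem~\ref{t:low} and
Hurwitz's theorem.

We prove (i). Let $R$ be as in Theorem~\ref{t:high}. By that theorem, \eqref{D2} holds for
$|\lambda|\ge R$. Apply Theorem~\ref{t:low} with a ball $\mathcal K$ whose interior contains
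$\{|\lambda|\le R\}\times[-\pi,\pi]$.

By (D3), there are $r_0,r_1>0$ such that $\Delta_0(\cdot,\xi)$ has two zeros in
$|\lambda|<r_0$, and none on $|\lambda|=r_0$, for all complex $|\xi|\le r_1$. The same is
then true of $\Delta$ for $\rho$ small. These zeros are the roots of a polynomial
$\lambda^2+p_1(\xi)\lambda+p_2(\xi)$. Its coefficients are given by Cauchy integrals, so they
are holomorphic and converge to their St.~Venant values as $\rho\to0$. Since $\Delta$ and
$d\Delta$ vanish at the origin, $p_1=O(\xi)$ and $p_2=O(\xi^2)$. This proves (D3).

The discriminant is therefore $\xi^2q(\xi)$ with $q$ holomorphic. By (H1), the limit of $q$
does not vanish at $\xi=0$. So, on a fixed disc about $\xi=0$, the roots are holomorphic
functions
\[
\lambda_j(\xi)=\alpha_j\xi+\beta_j\xi^2+O(\xi^3),\qquad j=1,2,
\]
which converge uniformly to the St.~Venant eigenvalues. In particular
$\alpha_1\ne\alpha_2$, which is (H1). By (D2), the limits of $\alpha_1,\alpha_2$ are purely
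imaginary, and the limits of $\beta_1,\beta_2$ have negative real parts. The symmetry
$(\lambda,\xi)\mapsto(\bar\lambda,-\xi)$ shows that $\alpha\mapsto-\bar\alpha$ permutes
$\alpha_1$ and $\alpha_2$. These are close to two distinct imaginary numbers, so each is
fixed, and $\re\alpha_j=0$ exactly. Consequently $\re\lambda_j(\xi)\le-\theta\xi^2$ and
$|\lambda_j(\xi)|\lesssim|\xi|$ for real $|\xi|\le r_2$, with $\theta,r_2>0$ independent of
$\rho$. This gives \eqref{D2} for $|\lambda|<r_0$ and $|\xi|<r_2$.

On the remaining compact part of $\{|\lambda|\le R\}\times[-\pi,\pi]$, (D1) and (D2) show
that $\Delta_0$ has no zero with $\re\lambda\ge-\theta'$, for some $\theta'>0$. By uniform
convergence, neither has $\Delta$. This completes the proof of \eqref{D2}, and \eqref{D2}
implies (D1).
\end{proof}

\appendix

\section{Eulerian and Lagrangian spectra}\label{app}

The stability conditions for \eqref{SV} do not depend on the choice between Eulerian and
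Lagrangian coordinates. This is noted in \cite{BJNRZ}; see also \cite{BMR}. We recall the
argument, since Proposition~\ref{p:onset} uses it.

Displace each fluid particle by $e^{\lambda t}\chi(x)$. The Eulerian perturbations
$(\eta,v)$, and the Lagrangian perturbations $(\dot\tau,\dot u)$ of $1/h$ and $u$, are
\[
\eta=-(h_0\chi)',\qquad v=\lambda\chi+U_0\chi'-U_0'\chi,\qquad
\dot\tau=\chi'/h_0,\qquad\dot u=\lambda\chi+U_0\chi'.
\]
Both linearized mass equations then hold identically. The two momentum equations are one
equation written in two coordinate systems, so their linearizations give the same
third-order equation for $\chi$. For $\lambda\ne0$, every solution of either linearized
system arises in this way, with
\[
\lambda\chi=v+U_0\eta/h_0=\dot u+m_0\dot\tau .
\]
The $3\times3$ monodromy matrices $\Psi(\lambda)$ of the two systems are therefore similar
for $\lambda\neq0$. By continuity, the two Evans functions
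$\det(\Psi(\lambda)-e^{i\xi}\,\mathrm I)$ coincide for all $\lambda$. Their zeros are the
eigenvalues, with algebraic multiplicity \cite{G}. Finally, the Lagrangian period is
$\int_0^{L_0}h_0\,dx$.

\end{document}
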